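\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\codim}{codim}

\title{Motives of punctual Hilbert schemes\\ satisfy Murphy's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

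\begin{document}
\maketitle

\begin{abstract}
We prove that the class of any scheme of finite type over $\Z$ is a linear combination of classes of punctual Hilbert schemes, with coefficients which are rational functions of the Lefschetz class. The proof combines a rigidity property of algebras with many relations and an interpolation in the number of variables.
\end{abstract}

The punctual Hilbert scheme $\Hilb^d(\A^n)_0$ parametrizes the ideals of colength $d$ in $n$ variables which are supported at the origin. We study its \emph{motive}
\[ h_{n,d}=[\Hilb^d(\A^n)_0]\in K_0(\mathrm{Sch}_\Z), \]
that is, its class in the Grothendieck ring of separated schemes of finite type over $\Z$. This class determines the number of points over each finite field. The simplest classes are the polynomials in $\LL=[\A^1]$, and explicit computations have produced such polynomials:
\begin{itemize}
\item For $n=2$, the punctual Hilbert scheme has a decomposition into affine cells, due to Ellingsrud and Str\o mme \cite{ES}.
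\item Graffeo, Monavari, Moschetti and Ricolfi computed the motive over $\C$ for $d\le 8$ and all $n$. They also proved that it agrees with the class of a Grassmannian modulo $\LL^{n-d+2}$ \cite{GMMR}.
\end{itemize}
They ask how far this polynomiality extends \cite[Questions 1.2 and 1.3]{GMMR}. The geometry, on the other hand, is known to be wild:
\begin{itemize}
\item Jelisiejew proved that Vakil's ``Murphy's law'' \cite{Vakil} holds up to retraction for the singularities of Hilbert schemes of points of $\A^{16}$ \cite{Jel}.
\item Farkas, Pandharipande and Sammartano constructed irrational components in Hilbert schemes of points of $\A^n$, for $n\ge 12$ \cite{FPS}.
\end{itemize}
These results do not constrain the motive, because the contribution of a complicated stratum may be cancelled by the others. For example, a plane cubic and its complement add up to $1+\LL+\LL^2$. For another family of schemes, this difficulty was overcome in the disproof of a conjecture of Kontsevich:

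\begin{thm*}[Belkale--Brosnan, \cite{BB}]
Over the ring $\Z[q][(q^i-q)^{-1}:i\ge2]$, the point counts of complements of graph hypersurfaces span the point counts of all schemes of finite type over $\Z$.
\end{thm*}

We show that punctual Hilbert schemes are universal in the same sense, already in the Grothendieck ring.

\begin{thm}\label{thm:main}
Let $X$ be a separated scheme of finite type over $\Z$. There exist finitely many pairs $(n_i,d_i)$, polynomials $A_i\in\Z[T]$, and a monic polynomial $\Delta\in\Z[T]$ without roots in $[2,\infty)$, such that
\[ \Delta(\LL)\cdot[X]=\sum_i A_i(\LL)\cdot[\Hilb^{d_i}(\A^{n_i})_0]\qquad\text{in }K_0(\mathrm{Sch}_\Z). \]
\end{thm}

Like Belkale and Brosnan, we end by encoding $X$ in a configuration of points. However, a graph can carry an arbitrary amount of combinatorial data, whereas we only have the two integers $n$ and $d$. Most of the work therefore goes into recovering configurations from the totals $h_{n,d}$. The method is to read off a new invariant when the number of variables is large, and then to bring this number back down by interpolation.

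\begin{rem*}
Replacing $\LL$ by $q$, we get one formula, valid for all prime powers $q$, which computes $\#X(\F_q)$ from numbers of ideals of finite colength in rings $\F_q[[x_1,\ldots,x_n]]$.
\end{rem*}

The theorem also has consequences for individual Hilbert schemes. We say that a property holds for \emph{almost all} $(n,d)$ if, for each large enough $d$, it fails for at most $d-1$ values of $n$.

\begin{cor}\label{cor:main}
Each of the following holds for almost all $(n,d)$.
\begin{enumerate}
\item[(a)] Fix an irreducible $\ell$-adic representation of $\mathrm{Gal}(\overline\Q/\Q)$ occurring in the cohomology of a smooth projective variety over $\Q$. One of its Tate twists has nonzero multiplicity in the alternating sum of the cohomology groups of $\Hilb^d(\A^n_{\overline\Q})_0$.
\item[(b)] Fix a simple Hodge structure occurring in the cohomology of a smooth projective variety defined over a number field. One of its Tate twists has nonzero multiplicity in the alternating sum of the cohomology groups of $\Hilb^d(\A^n_\C)_0$.
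\item[(c)] Fix a prime $p$. The virtual Poincar\'e polynomials of $\Hilb^d(\A^n)_0$ over $\F_p$ and over $\C$ are different.
\end{enumerate}
\end{cor}

In particular, the answer to the questions of \cite{GMMR} is negative for almost all $(n,d)$, in a strong form: every variety over a number field leaves a trace in the motive.

\section{Counting and interpolation}

Let $\Lambda$ be the ring obtained from $\Z[\LL]$ by inverting all monic polynomials without roots in $[2,\infty)$. Its units include $\LL$, $\LL^i-1$ and $[\GL_i]$. We set
\[ \Kc=K_0(\mathrm{Sch}_\Z)\otimes_{\Z[\LL]}\Lambda,\qquad \Hc=\sum_{n\ge0,\ d\ge1}\Lambda\cdot h_{n,d}\subseteq\Kc. \]
Theorem \ref{thm:main} says that $\Hc=\Kc$.

Throughout, $F$ is an arbitrary field. The sets we count consist of vectors and subspaces over $F$, subject to polynomial equations and rank conditions defined over $\Z$. They are the $F$-points of finite unions of schemes, so they have a class in $\Kc$. Recall that a $\Z[\LL]$-linear relation between schemes over a base $B$ holds as soon as it holds between their fibres over each point of $B$. (Spread out from a generic point, and use noetherian induction.) Hence we can count fibre by fibre, as with finite sets. We write $\sum_{b\in B}\omega(b)$ for the class of a scheme over $B$ whose fibre at $b$ has class $\omega(b)$, and extend this notation linearly. A reader only interested in point counts may take $F=\F_q$ and $\LL=q$.

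The class of the Grassmannian is
\[ \qb mj=\frac1{[\GL_j]}\prod_{i=0}^{j-1}(\LL^m-\LL^i). \]
This is a polynomial of degree $j$ in $\LL^m$, whose leading and constant coefficients are units, and it vanishes for $0\le m<j$. With $\mu_j=(-1)^j\LL^{\binom j2}$, we have $\sum_j\mu_j\qb mj=0$ for $m>0$. This gives M\"obius inversion over subspaces.

\begin{defi}
A sequence $f\colon\Z_{\ge0}\to\Kc$ is \emph{exponential} if there exist $c_1,\ldots,c_m\in\Kc$ and integer-valued polynomials $P_1,\ldots,P_m$ such that
\[ f(a)=\sum_{i=1}^m c_i\cdot\LL^{P_i(a)}\qquad\text{for all }a\ge0. \]
Grouping terms, we always assume that $P_i-P_j$ is non-constant for $i\ne j$.
\end{defi}

\begin{prop}\label{prop:interpolation}
If $f$ is exponential and $f(a)\in\Hc$ for all large $a$, then all $c_i$ belong to $\Hc$. In particular, $f(a)\in\Hc$ for all $a\ge0$.
\end{prop}
\begin{proof}
By Cramer's rule, it suffices to find large $a_1,\ldots,a_m$ such that the Laurent polynomial $\det(T^{P_i(a_j)})_{i,j\le m}$ is monic and positive on $[2,\infty)$. Order the $P_i$ so that $P_{i+1}-P_i\to+\infty$, and suppose that $a_1,\ldots,a_{m-1}$ have been chosen for $P_1,\ldots,P_{m-1}$. The determinant is $\sum_i T^{P_i(a_m)}M_i(T)$, where the cofactors $M_i$ do not depend on $a_m$, and $M_m$ is monic and positive on $[2,\infty)$. For $a_m$ large, the term $i=m$ dominates the sum of the others, both in degree and at every $T\ge2$.
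\end{proof}

\section{Algebras with many relations}\label{sec:rigidity}

We use Macaulay's inverse systems \cite{IK}. Let $V=F^g$, and let $D=D(V)=\bigoplus_i D_i$ be the graded dual of $\Sym V^*$. Given a basis of $V$, the space $D$ has a basis of (divided power) monomials. The $i$-th coordinate form acts by dividing a monomial by the $i$-th variable, or by $0$ if this is impossible. For a subspace $W\subseteq V$, the submodule $D(W)$ is the orthogonal of the ideal generated by $W^\perp$.

\begin{defi}
Let $\Ec(g,e)$ be the set of submodules $E\subseteq D$ such that $E\supseteq D_{\le1}$ and $\dim E/D_{\le1}=e$. For such an $E$, we let $E^+=\{f\in D\mid V^*f\subseteq E\}$ and
\[ r(E)=\dim E^+/E,\qquad s(E)=\dim E/(V^*E+D_{\le1}). \]
\end{defi}

Orthogonality identifies $\Ec(g,e)$ with the ideals of colength $1+g+e$, supported at the origin and contained in the square of the maximal ideal. The integer $r(E)$ is the minimal number of generators of the ideal at the origin. We show that, if this number is close to its maximum, then $E$ singles out a large subspace of $V$. The statement is in the spirit of Keevash's stability version of the Kruskal--Katona theorem \cite{Keevash}.

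\begin{thm}\label{thm:rigidity}
Fix $\gamma,b\ge0$. The following holds for all $a$ larger than a bound depending only on $\gamma$ and $b$. If $E\in\Ec\big(a+\gamma,\binom{a+1}2+b\big)$, then
\[ \dim E^+/D_{\le2}\ge\binom{a+2}3 \iff E\supseteq D_2(W)\text{ for some $W\subseteq V$ of dimension }a. \]
Moreover, the subspace $W$ is then unique.
\end{thm}

\begin{proof}
If $E\supseteq D_2(W)$, then $E^+\supseteq D_{\le2}+D_3(W)$, which gives the inequality. If $W\ne W'$ both have dimension $a$, then $D_2(W)+D_2(W')$ has dimension at least $\binom{a+1}2+a$, which gives uniqueness for $a>b$.

We now assume the inequality and construct $W$. Let $g=a+\gamma$. All implied constants depend only on $\gamma$ and $b$.

\medskip
(1) \emph{Leading monomials.} Fix a monomial order refining the degree, and let $\mathcal O$ be the set of leading monomials of $E$. Let $t_i$ be the number of its elements of degree $i$, and $t=\sum_{i\ge3}t_i$. We claim that $t\le b$, and that $\mathcal O$ contains all quadratic monomials in some $a$ variables.

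Call a monomial \emph{allowed} if each of its quotients by a variable lies in $\mathcal O$. Leading monomials of $E^+$ are allowed. View a monomial as a non-decreasing tuple of indices, so that dividing by a variable deletes a coordinate. By the Loomis--Whitney inequality \cite{LW}, a finite set of $(i+1)$-tuples whose $i+1$ coordinate deletions each have at most $t_i$ elements has size at most $t_i^{1+1/i}$. So there are at most $t^{4/3}$ allowed monomials of degree at least $4$, and the number $\tau$ of allowed cubic monomials satisfies
\begin{equation}\label{eq:tau}
\tau\ge\binom{a+2}3-t^{4/3}.
\end{equation}
Call a quadratic monomial \emph{missing} if it is not in $\mathcal O$. Let $m$ be the number of missing monomials, and $\kappa=\binom{g+2}3-\tau$ the number of their cubic multiples. We have
\[ m=\gamma a+t+O(1),\qquad \kappa\le\tfrac12\gamma a^2+t^{4/3}+O(a). \]
A cubic monomial has at most three quadratic divisors, so $\kappa\ge mg/3$. Since $t=O(a^2)$, we have $t^{4/3}=O(ta^{2/3})$. It follows that $t=O(a)$ and $m=O(a)$.

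Let $\delta_v\le g$ be the number of missing monomials divisible by the variable $v$. Two distinct quadratic monomials have one common cubic multiple if they share a variable, and none otherwise. Therefore $\kappa\ge mg-\sum_v\binom{\delta_v}2$, hence
\[ \sum_v\delta_v^2\ge\gamma a^2+2ta-O(a^{4/3}). \]
Let $B=\{v\mid\delta_v>a^{2/3}\}$. As $\sum_v\delta_v\le2m$, we have $|B|=O(a^{1/3})$ and
\[ \sum_{v\in B}\delta_v^2\ge\gamma a^2+2ta-O(a^{5/3}),\qquad \sum_{v\in B}\delta_v\le m+|B|^2\le\gamma a+t+O(a^{2/3}). \]
Together, these give
\[ ta+\sum_{v\in B}\delta_v(g-\delta_v)=O(a^{5/3}). \]
So $t=O(a^{2/3})$, and the two previous bounds yield $\sum_{v\in B}\delta_v=\gamma a+O(a^{2/3})$. Moreover, for $B'=\{v\in B\mid\delta_v>g/2\}$, both $\sum_{B\setminus B'}\delta_v$ and $\sum_{B'}(g-\delta_v)$ are $O(a^{2/3})$. Thus $|B'|\,g=\gamma a+O(a^{2/3})$, which forces $|B'|=\gamma$.

Let $p$ be the number of quadratic monomials of $\mathcal O$ involving a variable of $B'$, and $m_0$ the number of missing monomials in the other $a$ variables. We have $p=O(a^{2/3})$, and counting the elements of $\mathcal O$ gives $p+t=b+m_0$. At most $\gamma p^2$ allowed cubic monomials involve $B'$, so $\tau\le\binom{a+2}3-m_0a/3+\gamma p^2$. By \eqref{eq:tau},
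\[ m_0a/3\le\gamma p^2+t^2\le(\gamma+1)(p+t)^2=(b+m_0)\cdot O(a^{2/3}). \]
For $a$ large we get $m_0=0$, hence $t\le b$. This proves the claim.

\medskip
(2) \emph{Back to $E$.} Let $Q=E\cap D_2$, with orthogonal $Q^\perp\subseteq\Sym^2V^*$, and consider the graded algebra $A=\Sym V^*/(Q^\perp)$. Then $A_2$ is dual to $Q$ and $A_3$ is dual to $E^+\cap D_3$. Since $t\le b$, we have $\dim A_3\ge\binom{a+2}3-b^2$.

Let $y_1,\ldots,y_\gamma\in V^*$ be the coordinate forms corresponding to $B'$, and $Z$ the span of the others. By the claim, $\Sym^2Z\to A_2$ is injective, with cokernel of dimension at most $b$. So the subspace
\[ J=\{z\in Z\mid y_iz\in\Sym^2Z\text{ in $A_2$, for all }i\} \]
has codimension at most $\gamma b$. Write $Z=J\oplus U$. In $A_3$, we have
\[ y_iJZ\subseteq\Sym^3Z,\qquad y_iy_jJ\subseteq y_i\Sym^2Z\subseteq y_iJZ+y_i\Sym^2U. \]
Hence $A_3$ is spanned by $\Sym^3Z$ and by the cubics in $U,y_1,\ldots,y_\gamma$. Comparing dimensions, the kernel $N$ of $\Sym^3Z\to A_3$ has dimension $O(1)$.

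Fix $i$, and define $f\colon J\to\Sym^2Z$ by $y_iz=f(z)$ in $A_2$. Fix a nonzero $z_0\in J$. The linear map $z\mapsto z_0f(z)-zf(z_0)$ takes values in $N$, so its kernel $J_i$ has codimension $O(1)$. In particular $J_i$ contains a form which is not proportional to $z_0$. By unique factorization in $\Sym Z$, we get $f(z_0)=\ell_iz_0$ for some $\ell_i\in Z$, and then $f(z)=\ell_iz$ for all $z\in J_i$.

The independent forms $y_i'=y_i-\ell_i$ therefore annihilate $J'=J\cap\bigcap_iJ_i$ in $A$, and $\dim J'=a-O(1)$. Any element of $Q^\perp$ is congruent to some $f_0\in\Sym^2Z$ modulo the ideal $(y_1',\ldots,y_\gamma')$. Multiplying by $J'$ gives $J'f_0\subseteq N$. As $\dim J'>\dim N$, we must have $f_0=0$. We conclude that $Q^\perp\subseteq(y_1',\ldots,y_\gamma')$, that is, $Q\supseteq D_2(W)$ where $W$ is the common kernel of the $y_i'$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

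\subsection{Fixing the number of relations}

Let $Y(g,e)=[\Ec(g,e)]$. We start from the stratification by embedding dimension, as in \cite{GMMR}. Consider a point of $\Hilb^d(\A^n)_0$ whose subscheme has a given tangent space of dimension $g$. In adapted coordinates, its algebra is generated by $x_1,\ldots,x_g$, and the images of the other $n-g$ coordinates are arbitrary in the square of the maximal ideal. Therefore
\begin{equation}\label{eq:embdim}
h_{n,d}=\sum_{g=0}^{d-1}\qb ng\,\LL^{(n-g)(d-1-g)}\,Y(g,d-1-g).
\end{equation}
For fixed $d$ this system is unitriangular, so $Y(g,e)\in\Hc$ for all $g,e$.

\begin{prop}\label{prop:relations}
For all $g,e,t\ge0$, we have $\displaystyle\sum_{E\in\Ec(g,e)}\LL^{t\,r(E)}\in\Hc$.
\end{prop}
\begin{proof}
We first show that the polynomials $G_{u,e}(z)=\sum_{E\in\Ec(u,e)}z^{s(E)}$ have coefficients in $\Hc$.

The \emph{support} of $E\in\Ec(g,e)$ is the smallest subspace $U\subseteq V$ such that $U^\perp$ annihilates $E/D_{\le1}$. Its dimension is the rank of $V^*\to\mathrm{End}(E/D_{\le1})$, which is at most $e^2$.

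Fix $U$ of dimension $u$, and let $\delta=\binom{g+1}2-\binom{u+1}2$. The submodule of $D/D_{\le1}$ annihilated by $U^\perp$ is the direct sum of $D(U)/D_{\le1}(U)$ and of a trivial module $F^\delta$, spanned by the remaining quadratic monomials. A submodule of this direct sum is given by its projection $M$ to the first factor, its intersection $K$ with the second, and a module homomorphism $M\to F^\delta/K$. So the $E$ with support contained in $U$ have class
\begin{equation}\label{eq:Phi}
\sum_{j=0}^e\qb\delta j\,G_{u,e-j}(\LL^{\delta-j}).
\end{equation}
Substituting $\LL^\delta=z\LL^{-\binom{u+1}2}$ turns this expression into a polynomial $\Phi_{u,e}(z)\in\Kc[z]$, independent of $g$, to be evaluated at $z=\LL^{\binom{g+1}2}$. By M\"obius inversion, support exactly $U$ corresponds to $\Psi_{u,e}=\sum_i\mu_{u-i}\qb ui\Phi_{i,e}$. For any fixed $u_0\ge e^2$, we obtain
\begin{equation}\label{eq:Yexp}
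Y(g,e)=\sum_{u=0}^{u_0}\qb gu\,\Psi_{u,e}\Big(\LL^{\binom{g+1}2}\Big)\qquad\text{for all }g\ge0.
\end{equation}
This sequence is exponential in $g$, with exponents $ig+j\binom{g+1}2$. By Proposition \ref{prop:interpolation}, its coefficients lie in $\Hc$. As $\qb gu$ has degree $u$ in $\LL^g$ with unit leading coefficient, the same is true of the coefficients of all $\Psi_{u,e}$, and hence of all $\Phi_{u,e}$. By \eqref{eq:Phi} and induction on $e$, it is true of all $G_{u,e}$.

Finally, we count in two ways the pairs $E\subseteq E'$ with $V^*E'\subseteq E$ and $\dim E'/E=j$. (This is the correspondence familiar from Hilbert schemes of surfaces.) We get
\[ \sum_{E\in\Ec(g,e)}\qb{r(E)}j=\sum_{E'\in\Ec(g,e+j)}\qb{s(E')}j\in\Hc. \]
Since $\LL^{tr}$ is a $\Lambda$-linear combination of $\qb r0,\ldots,\qb rt$ with coefficients independent of $r$, the result follows.
\end{proof}

\subsection{Marking subspaces}

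A \emph{mark} of $E$ is a subspace $W\subseteq V$ such that $D_2(W)\subseteq E$. Let $\nu_c(E)$ be the class of the marks of dimension $c$. For a tuple $\mathbf c=(c_1,\ldots,c_k)$, let $\nu_{\mathbf c}(E)=\prod_i\nu_{c_i}(E)$ be the class of tuples of marks. Theorem \ref{thm:rigidity} provides a mark of large dimension, and the next proposition will let us shrink it.

\begin{prop}\label{prop:exponential}
Fix $\gamma,b,t\ge0$ and $\mathbf c$. For $a\ge0$, let $W=F^a$, $V=W\oplus F^\gamma$ and
\[ N(a)=\sum_E\LL^{t\,r(E)}\,\nu_{\mathbf c}(E), \]
where the sum runs over the $E\in\Ec\big(a+\gamma,\binom{a+1}2+b\big)$ containing $D_2(W)$. Then the sequence $N$ is exponential.
\end{prop}
\begin{proof}
Let $E_0=D_{\le1}+D_2(W)$ and $M=D_{\le b+3}/E_0$. As $E/E_0$ has dimension $b$, it is killed by any product of $b$ linear forms. So $E/E_0$ and $E^+/E_0$ are submodules of $M$.

We equip $E$ with a basis $\varphi_1,\ldots,\varphi_b$ of $E/E_0$, with $t$ arbitrary elements $\varphi_{b+1},\ldots,\varphi_{b+t}$ of $E^+/E_0$, and with a basis of each of the $k$ marks. The resulting class is $N(a)$ times the unit $\LL^{bt}[\GL_b]\prod_i[\GL_{c_i}]$. The conditions on $(\varphi_i)\in M^{b+t}$ are that $\varphi_1,\ldots,\varphi_b$ be independent, and that
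\begin{equation}\label{eq:system}
\xi\varphi_i=\sum_{j=1}^b\xi(v_{ij})\,\varphi_j\quad(\xi\in V^*,\ i\le b+t),\qquad m=\sum_{j=1}^b\alpha_{mj}\,\varphi_j
\end{equation}
hold in $M$, for some vectors $v_{ij}\in V$ and scalars $\alpha_{mj}$. Here $m$ runs over the quadratic monomials in the basis of each mark. The $v_{ij}$ and $\alpha_{mj}$ are unique, so we may count them along with the rest.

We remove the independence of $\varphi_1,\ldots,\varphi_b$ by M\"obius inversion. That is, we sum over subspaces $R\subseteq F^b$ with weight $\mu_{\dim R}$, and add to \eqref{eq:system} the equations $\sum_j\rho_j\varphi_j=0$ for $\rho\in R$. Let $x$ denote the data formed by $R$, the $v_{ij}$, the $\alpha_{mj}$ and the bases of the $k$ subspaces. For fixed $x$, the $\varphi_i$ are now subject to an affine linear system.

Let $U\subseteq W$ be the span of the $W$-components of all vectors in $x$. Its dimension $u$ is bounded independently of $a$. At the cost of a factor $\qb au$ we may assume $U=F^u$, and then $x$ ranges over a scheme which does not depend on $a$.

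Grade $M$ by the exponents $\beta\in\Z_{\ge0}^{a-u}$ of the last $a-u$ variables of $W$. The corresponding coordinate forms vanish on all $v_{ij}$, and each $m$ has degree $\beta=0$. Therefore the system splits into independent systems, one for the components of the $\varphi_i$ in each degree $\beta$.
\begin{itemize}
\item For $\beta=0$, the system depends only on $x$.
\item For $\beta\ne0$, it is homogeneous, and depends only on $x$ and on the list of nonzero entries of $\beta$. Only finitely many lists are relevant, as their sum is at most $b+3$. A list of length $j$ arises from $\binom{a-u}j$ values of $\beta$.
\end{itemize}
Stratify the scheme of all $x$ by the dimensions of these finitely many homogeneous solution spaces. Each stratum contributes a term
\[ \qb au\cdot\theta\cdot\LL^{\sum_j n_j\binom{a-u}j}, \]
with $\theta\in\Kc$ and $n_j\in\Z_{\ge0}$ independent of $a$. This formula remains correct for $0\le a<u$, where the first factor vanishes. So $N$ is exponential.
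\end{proof}

\begin{prop}\label{prop:marks}
For all $g,e,t\ge0$ and all $\mathbf c$, we have $\displaystyle\sum_{E\in\Ec(g,e)}\LL^{t\,r(E)}\,\nu_{\mathbf c}(E)\in\Hc$.
\end{prop}
\begin{proof}
We argue by induction on the length of $\mathbf c$, starting from Proposition \ref{prop:relations}. Suppose the statement holds for $\mathbf c$. By Proposition \ref{prop:interpolation} in the variable $t$, it still holds if we restrict the sum to a given value of $r(E)$.

Fix $\gamma,b,t$, and take $g=a+\gamma$ and $e=\binom{a+1}2+b$. Summing over pairs $(E,W)$, we have
\[ \qb{a+\gamma}a\,N(a)=\sum_{E\in\Ec(g,e)}\LL^{t\,r(E)}\,\nu_{\mathbf c}(E)\,\nu_a(E)\qquad\text{for all }a\ge0. \]
For large $a$, Theorem \ref{thm:rigidity} says that $\nu_a(E)$ equals $1$ if $r(E)\ge\binom{a+2}3+\binom{g+1}2-e$, and $0$ otherwise. So the right-hand side lies in $\Hc$ for large $a$. As $\qb{a+\gamma}a$ is a unit, Propositions \ref{prop:interpolation} and \ref{prop:exponential} show that it lies in $\Hc$ for all $a$.

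This covers all $(a,g,e)$ with $g\ge a$ and $e\ge\binom{a+1}2$. In the other cases $\nu_a(E)=0$. Thus the statement holds for the tuple $(\mathbf c,a)$.
\end{proof}

\subsection{Forgetting the algebra}

A \emph{configuration} is a tuple $(W_1,\ldots,W_k)$ of subspaces of $V=F^g$. Its \emph{quadratic rank} is the dimension of $Q=\sum_iD_2(W_i)$.

\begin{prop}\label{prop:quadratic}
The class of configurations with prescribed dimensions $\dim W_i=c_i$ and prescribed quadratic rank $e$ lies in $\Hc$.
\end{prop}
\begin{proof}
Fix a configuration and some $E\in\Ec(g,e)$ containing $Q$. Sum $\mu_{\dim E/E'}$ over all subspaces $E'$ between $D_{\le1}+Q+V^*E$ and $E$. The result is $1$ if these two modules are equal, and $0$ otherwise. By Nakayama's lemma, they are equal exactly when $E=D_{\le1}+Q$. Summing over all $E$ and all configurations, we see that the required class is
\[ \sum_{j=0}^e\mu_j\sum_{E'\in\Ec(g,e-j)}\qb{r(E')}j\,\nu_{\mathbf c}(E'). \]
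It lies in $\Hc$ by Proposition \ref{prop:marks}.
\end{proof}

\subsection{From one rank to all ranks}

For a nonempty $I\subseteq\{1,\ldots,k\}$, let $W_I=\sum_{i\in I}W_i$. A further interpolation recovers all the $\dim W_I$ from the quadratic rank.

\begin{prop}\label{prop:ranks}
The class of configurations in $F^g$ with prescribed values of all the $\dim W_I$ lies in $\Hc$.
\end{prop}
\begin{proof}
Call a family $\Fc$ of nonempty subsets \emph{good} if, for every $g$, prescribing the quadratic rank and $(\dim W_I)_{I\in\Fc}$ always gives a class in $\Hc$. The family of singletons is good by Proposition \ref{prop:quadratic}. It suffices to show that, if $\Fc$ is good and contains the singletons, then $\Fc\cup\{S\}$ is good for any nonempty $S$.

Let $\delta_I=\codim W_I$ if $I$ meets $S$, and $\delta_I=\dim W_I$ otherwise. We fix $(\delta_I)_{I\in\Fc}$ and let $g$ vary. The spaces
\[ A=\sum_{i\notin S}W_i\subseteq V\qquad\text{and}\qquad B=\sum_{i\in S}W_i^\perp\subseteq V^* \]
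have bounded dimensions $m$ and $n$. Choose bases of both, which multiplies classes by the unit $[\GL_m][\GL_n]$. The \emph{pattern} of a configuration with such bases consists of the subspaces $W_i\subseteq F^m$ for $i\notin S$, the subspaces $W_i^\perp\subseteq F^n$ for $i\in S$, and the matrix of the pairing $B\times A\to F$. Patterns form a scheme of finite type, independent of $g$.

Fix a pattern whose pairing has rank $\rho$. To realize it is to choose $m$ independent vectors and $n$ independent forms with the given pairing. After a change of basis, $\rho$ of the forms have independent restrictions to $A$ and the others vanish on $A$. So the realizations have class
\begin{equation}\label{eq:pattern}
\prod_{i=0}^{m-1}(\LL^g-\LL^i)\cdot\LL^{\rho(g-m)}\cdot\prod_{i=0}^{n-\rho-1}(\LL^{g-m}-\LL^i)\qquad\text{for all }g\ge0.
\end{equation}
They exist exactly when $g\ge g_0=m+n-\rho$, and then form a single $\GL_g(F)$-orbit. In particular, each of them is obtained from a realization $(W_i')$ in a space $V'$ of dimension $g_0$ by setting $V=V'\oplus K$, with $W_i=W_i'\oplus K$ for $i\in S$ and $W_i=W_i'$ for $i\notin S$. It follows that all the $\delta_I$ depend only on the pattern. Moreover,
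\[ \sum_iD_2(W_i)=D_2(K)\oplus(K\otimes W_S')\oplus\sum_iD_2(W_i'). \]
The codimension of this space in $D_2(V)$ is therefore $\delta_S\cdot g+\varepsilon$, where the integer $\varepsilon$ depends only on the pattern. The pair $(\delta_S,\varepsilon)$ takes finitely many values.

Fix one of these values, and let $f(g)$ be the class of the corresponding configurations in $F^g$. By \eqref{eq:pattern}, the sequence $f$ is exponential. For large $g$, the integer $\delta_S\cdot g+\varepsilon$ determines $(\delta_S,\varepsilon)$, so $f(g)$ is obtained by prescribing only the quadratic rank and $(\dim W_I)_{I\in\Fc}$. As $\Fc$ is good, $f(g)\in\Hc$ for large $g$, hence for all $g$ by Proposition \ref{prop:interpolation}. For a given $g$, prescribing $(\delta_S,\varepsilon)$ is the same as prescribing $\dim W_S$ and the quadratic rank. So $\Fc\cup\{S\}$ is good.
\end{proof}

\subsection{Conclusion}

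We finish with the constructions of von Staudt, as used by Mn\"ev \cite{Mnev} and in \cite{BB}. Classes of affine schemes generate $K_0(\mathrm{Sch}_\Z)$, so we may suppose that $X$ is affine. Adding variables, we may also suppose that its equations have the form $x=1$, $z=x+y$ or $z=xy$.

A \emph{frame} in $\mathbb P^2$ is an ordered triangle, together with three collinear points, one on each side and distinct from the vertices. The class of all frames is the unit $\LL^3(\LL^2-1)(\LL^3-1)$. Let $P_{ij}(x)=[e_i-xe_j]$, so that $P_{ij}$ parametrizes the line through $[e_i]$ and $[e_j]$, minus the point $[e_j]$. Any frame is projectively equivalent to
\[ [e_1],\ [e_2],\ [e_3],\ P_{12}(1),\ P_{23}(1),\ P_{13}(1). \]
Computing determinants, we find:
\begin{itemize}
\item The points $P_{12}(x)$, $P_{23}(y)$, $P_{13}(z)$ are collinear if and only if $z=xy$.
\item The line through $P_{12}(x),[e_3]$ and the line through $P_{13}(y),[e_2]$ meet in the single point $[e_1-xe_2-ye_3]$. This point is collinear with $P_{23}(1)$ and $P_{12}(z)$ if and only if $z=x+y$.
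\end{itemize}
We represent each variable $x$ by three points $P_{12}(x)$, $P_{23}(x)$, $P_{13}(x)$. The first item, applied with $P_{23}(1)$ and with $P_{12}(1)$, forces their parameters to agree. Each equation of $X$ then becomes a coincidence or a collinearity, with one uniquely determined extra point for each addition.

We have described a set of configurations of one-dimensional subspaces of $F^3$, by conditions on the integers $\dim W_I$ only. Its class is $\LL^3(\LL^2-1)(\LL^3-1)\cdot[X]$. By Proposition \ref{prop:ranks} we get $[X]\in\Hc$, and clearing denominators proves Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:main}}

Let $\lambda$ be a nonzero additive map from $K_0(\mathrm{Sch}_\Z)$ to a $\Q(T)$-vector space, such that $\lambda(\LL x)=T\lambda(x)$. We claim that $\lambda(h_{n,d})\ne0$ for almost all $(n,d)$. Composing with a linear form, we may assume that $\lambda$ takes values in $\Q(T)$. It extends to $\Kc$.

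By Theorem \ref{thm:main} and \eqref{eq:embdim}, there is some $e$ such that $g\mapsto\lambda(Y(g,e))$ is not identically zero. By \eqref{eq:Yexp}, this sequence is a nontrivial $\Q(T)$-linear combination of the $T^{ig+j\binom{g+1}2}$. Looking at degrees, it is nonzero for all large $g$. Hence $\lambda(Y(d-1-e,e))\ne0$ for all large $d$.

Fix such a $d$. By \eqref{eq:embdim}, $\lambda(h_{n,d})$ is a polynomial of degree at most $d-1$ in $T^n$. The term of index $g$ is either zero, or vanishes to order exactly $d-1-g$ at the origin. So this polynomial is nonzero and has at most $d-1$ roots, which proves the claim.

For (a) and (b), let $\sigma$ be the given representation or Hodge structure. We take $\lambda([X])=\sum_jm_jT^j$, where $m_j$ is the multiplicity of the Tate twist $\sigma(-j)$ in $\sum_i(-1)^i[H^i_c(X)]$, computed over $\overline\Q$ or over $\C$ respectively. Consider a smooth projective variety in which $\sigma$ occurs, viewed as a scheme over $\Q$. By purity, $\sigma$ occurs in only one degree. So $\lambda$ is nonzero on any model of this variety over $\Z$.

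For (c), recall that the virtual Poincar\'e polynomial is $\sum_{i,j}(-1)^i\dim\mathrm{gr}^W_jH_c^i\cdot u^j$. We take for $\lambda([X])\in\Q(u)$ the difference between these polynomials for $X_{\F_p}$ and $X_\C$, with $T=u^2$. It is nonzero on $\mathrm{Spec}\,\F_p$. \qed

\section{Final remarks}

\subsection{Arbitrary support}

Decomposing a finite subscheme of $\A^n$ according to its support gives an Euler product for $\sum_d\#\Hilb^d(\A^n)(\F_q)\,t^d$. It shows that
\[ \#\Hilb^d(\A^n)(\F_q)-q^n\cdot\#\Hilb^d(\A^n)_0(\F_q) \]
is a polynomial, with rational coefficients, in $q$ and the numbers $\#\Hilb^{d'}(\A^n)_0(\F_{q^j})$ for $d'<d$. These relations can be solved for the punctual counts, by induction on $d$. Together with Theorem \ref{thm:main}, they express any $\#X(\F_q)$ as a polynomial over $\Q(q)$ in the numbers of ideals of given finite colength in the rings $\F_{q^j}[x_1,\ldots,x_n]$.

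\subsection{Fixed dimension}

Each of our interpolations increases the number of variables, and we have not estimated the pairs $(n_i,d_i)$ needed for a given $X$. The proof therefore does not tell whether Theorem \ref{thm:main} holds with all $n_i$ equal to a fixed $n$, independent of $X$. It fails for $n\le2$ by \cite{ES}. The case $n=3$ seems the most interesting one, and would require a substitute for Proposition \ref{prop:relations} in which only the colength varies.

\end{document}
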